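\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Ha}{\mathcal{H}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{On the sharpness of the periodic upper bound for singular
perturbation problems with differential constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
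For energies $\int_\Omega\frac1\e F(\e^n\nabla^nv,\dots,\e\nabla v,v)\,dx$ with
$v=(\nabla u,h,\psi)$ and $\Div h=0$, Poliakovsky proved an upper bound
$K_{per}$, given by periodic profiles, and a lower bound $K^*$. He asked
whether they coincide and conjectured that $K^*$ is the $\Gamma$-limit at
bounded $BV$ functions. We prove that $K_{per}=K^*$ is the full $\Gamma$-limit,
in every dimension and for every order $n$, if $F$ has two wells with different
gradient components and power growth around them. This removes the symmetry
hypothesis from the theorem of Conti, Fonseca and Leoni on solid-solid phase
transitions. We also show that in general the answer to the question is
negative and the conjecture is false, already for
$\int\e|\nabla^2u|^2+\frac1\e W(\nabla u)$ in the plane with a coercive $C^1$
potential having finitely many zeros.
\end{abstract}

\section{Introduction}
\begin{definition}
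Let $I_\e$, $\e>0$, be functionals on a metric space with values in
$[0,+\infty]$. The numbers $(\Gamma\text{-}\liminf I_\e)(v)$ and
$(\Gamma\text{-}\limsup I_\e)(v)$ are the infima of $\liminf_{\e\to0}I_\e(v_\e)$
and of $\limsup_{\e\to0}I_\e(v_\e)$ over all families $v_\e\to v$. If they agree,
their common value is the $\Gamma$-limit at $v$.
\end{definition}

A $\Gamma$-limit is therefore found by matching a lower bound, valid for all
families, with an upper bound, attained by one of them. This paper is about
whether the bounds obtained by Poliakovsky in \cite{PI,PII} match.

Let $N\ge2$ and $\V:=\R^{k\times N}\times\R^{d\times N}\times\R^m$. For an open
set $U\subset\R^N$ let $\B(U)$ be the space of fields
$v=(\nabla u,h,\psi)\in L^1_{loc}(U,\V)$ with $u\in W^{1,1}_{loc}(U,\R^k)$ and
$\Div h=0$. Given a continuous $F\ge0$, put
\begin{equation}\label{energy}
I_\e(v;U):=\int_U\frac1\e F\big(\e^n\nabla^nv,\dots,\e\nabla v,v\big)\,dx
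\qquad\text{for }v\in\B(U)\cap W^{n,1}_{loc},
\end{equation}
and $I_\e(v;U):=+\infty$ otherwise. We write $I_\e(v)$ if $U=\Omega$. The
\emph{wells} are the points of $Z:=\{b\in\V:F(0,\dots,0,b)=0\}$. There are two
basic cases.
\begin{itemize}
\item First order problems, where $v=\psi$ is unconstrained. They go back to
Modica and Mortola \cite{MM}; see also \cite{FonP}.
\item Second order problems, where $v=\nabla u$. The model is the energy of
solid-solid phase transitions,
\begin{equation}\label{second}
\int_\Omega\e|\nabla^2u|^2+\frac1\e W(\nabla u)\,dx .
\end{equation}
\end{itemize}

\begin{definition}[\cite{PI}]
For $\nu\in S^{N-1}$ let $Q(\nu)=Q(-\nu)$ be an open unit cube centered at $0$
with edges parallel to an orthonormal base $\nu,\nu_2,\dots,\nu_N$. Let
$\eta=\eta(v^+,v^-,\nu)$ be equal to $v^\pm$ on $\{\pm x\cdot\nu>0\}$. We call
this jump \emph{admissible} if $v^\pm\in Z$ are distinct and $\eta\in\B(\R^N)$.
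Let $\mathcal D_{per}$ consist of the fields in $C^n\cap\B(\R^N)$ which have the
periods $\nu_2,\dots,\nu_N$ and equal $v^\pm$ on $\{\pm x\cdot\nu\ge1/2\}$. Set
\begin{align*}
E_{per}(v^+,v^-,\nu)&:=\inf\big\{I_\e(v;Q(\nu)):\ \e>0,\
v\in\mathcal D_{per}\big\},\\
E_{abst}(v^+,v^-,\nu)&:=\big(\Gamma\text{-}\liminf I_\e(\cdot\,;Q(\nu))\big)(\eta).
\end{align*}
For $v\in BV(\Omega,Z)\cap\B(\Omega)$ set
\[
K_{per}(v):=\int_{\Omega\cap J_v}E_{per}(v^+,v^-,\nu_v)\,d\Ha^{N-1},
\]
and define $K^*(v)$ in the same way with $E_{abst}$.
\end{definition}
We take $\Gamma$-limits in $L^1$. The approximating families constructed below
converge in all Lebesgue spaces with finite exponent, so our results hold in
each of these topologies.

By rescaling, $E_{abst}\le E_{per}$. The main theorem of \cite{PI} gives
$(\Gamma\text{-}\limsup I_\e)(v)\le K_{per}(v)$ if $F\in C^1$ and $v$ extends to
a field in $\B(\R^N)\cap BV\cap L^\infty$ with $|Dv|(\partial\Omega)=0$. In
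\cite{PII} it is shown that $K^*$ is a lower bound, and that $K^*=K_{per}$ for
first order problems under growth conditions. Both papers state the following
problems.
\begin{itemize}
\item[{\bf(Q)}] Is $E_{abst}=E_{per}$ in general?
\item[{\bf(C)}] The conjecture that $K^*(v)$ is the $\Gamma$-limit whenever
$v\in BV\cap L^\infty$.
\end{itemize}

Under a differential constraint, (Q) has been open even for \eqref{second} with
two quadratic wells $A,B$. Conti, Fonseca and Leoni \cite{CFL} found the
$\Gamma$-limit under either of two additional hypotheses. The first forces
optimal profiles to be one-dimensional. The second is that $W$ is even in each
tangential column, so that a profile can be made periodic by reflections. They
also showed that one-dimensional profiles need not be optimal. Deutsch \cite{D}
proved $E_{abst}=E_{per}$ without symmetry for $N=2$ and quadratic growth,
provided that $E_{abst}$ is less than three times the geodesic distance between
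the wells. The recent result \cite{DDFS} for space-dependent wells assumes a
condition that gives one-dimensional profiles. For frame-indifferent two-well
potentials, $\Gamma$-convergence to $K^*$ is due to Conti and Schweizer
\cite{CS} when $N=2$; Davoli and Friedrich \cite{DF} treat higher dimensions
with an additional penalization.

Our first result needs no symmetry, no bound on $E_{abst}$ and no restriction on
the dimension. We assume that $Z=\{\alpha,\beta\}$, that \emph{the
$\R^{k\times N}$-components of $\alpha$ and $\beta$ are different}, and that
\begin{equation}\label{H}
\frac1C\Big(|\xi_n|^q+\dist(b,Z)^p\Big)\le F(\xi_n,\dots,\xi_1,b)
\le C\Big(\sum_{j=1}^n|\xi_j|^q+\dist(b,Z)^p\Big),
\end{equation}
where $1<q\le p<\infty$, and $q=p$ if $n\ge2$.

\begin{theorem}\label{thmA}
Let $F$ be continuous and satisfy these assumptions, and let
$\Omega\subset\R^N$ be a bounded Lipschitz domain.
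\begin{itemize}
\item[(a)] $E_{abst}=E_{per}$ for every admissible jump.
\item[(b)] If $\e_i\to0$ and $\sup_iI_{\e_i}(v_i)<\infty$, then a subsequence of
$v_i$ converges in $L^1$ to an element of $BV(\Omega,Z)\cap\B(\Omega)$.
\item[(c)] The $\Gamma$-limit of $I_\e$ exists on all of $L^1(\Omega,\V)$. It
equals $K_{per}=K^*$ on $BV(\Omega,Z)\cap\B(\Omega)$ and $+\infty$ elsewhere.
\end{itemize}
\end{theorem}

Since \eqref{second} is invariant under $u(x)\mapsto-u(-x)$, the two
orientations of an interface have the same cost, and we obtain:

\begin{corollary}
Let $A-B=a\otimes\nu\ne0$ with $|\nu|=1$, and let $W\in C(\R^{k\times N})$ be
comparable to $\dist(\cdot,\{A,B\})^p$ for some $p\ge2$. Then on every bounded
Lipschitz domain the $\Gamma$-limit of \eqref{second} is
$E_{per}(A,B,\nu)\,\Ha^{N-1}(J_{\nabla u})$ if $\nabla u\in BV(\Omega,\{A,B\})$,
and $+\infty$ otherwise.
\end{corollary}

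Our second result settles (Q) and (C) in the negative. It also shows that
Theorem \ref{thmA} fails if the two bounds in \eqref{H} are allowed to have
different exponents near the wells, however close these exponents are.

\begin{theorem}\label{thmB}
There is $c_0>0$ with the following property. Let $N=2$, $p>2$ and
$0<\delta<c_0$. In each of the cases below there is $W\in C^1$, with a finite
zero set $Z$ and with
\begin{equation}\label{gap}
C^{-1}\dist(\cdot,Z)^p\le W\le C\big(\dist(\cdot,Z)^2+\dist(\cdot,Z)^p\big),
\end{equation}
such that $I_\e(v)=\int_\Omega\e|\nabla v|^2+\frac1\e W(v)\,dx$ behaves as
stated.
\begin{itemize}
\item[(a)] The fields are $v=\nabla u$ with $u$ valued in $\R^5$, and $Z$ has
two points. For an admissible jump $\eta$ and $\Omega=Q(\nu)$,
\[
E_{abst}\le(\Gamma\text{-}\limsup I_\e)(\eta)\le\delta<c_0\le E_{per}.
\]
\item[(b)] Either the fields are as in (a) and $Z$ has five points, or they are
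$v=(\nabla u,\psi)$ with $(u,\psi)$ valued in $\R^4\times\R^2$ and $Z$ has two
points. There are a disc $\Omega$ and $v\in BV(\R^2,Z)\cap\B(\R^2)$, compactly
supported in $\Omega$, with
\[
K^*(v)\le\delta<c_0\le(\Gamma\text{-}\liminf I_\e)(v).
\]
Moreover, no $\Gamma$-limit of $I_\e$ along a sequence has the form
$\int_{J_v}E(v^+,v^-,\nu_v)\,d\Ha^1$ on $BV(\Omega,Z)\cap\B(\Omega)$, whatever
the density $E$.
\end{itemize}
\end{theorem}

The difficulty in Theorem \ref{thmA} is to impose lateral boundary values on an
optimal sequence. A convex combination of two configurations is far from the
wells wherever their phases differ, and this set can have volume much larger
than $\e$. We therefore truncate the one scalar component of $u$ that carries
the phase between two slightly tilted copies of the flat profile. Truncation
keeps the gradient near the wells. It creates new interfaces, but we show that
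their area is negligible for a suitable truncation level. Theorem \ref{thmB}
rests on a null Lagrangian whose integral vanishes for periodic profiles, while
for other profiles its flux can escape to infinity at almost no cost.

Several ingredients come from earlier work. The concentration of the energy of
optimal sequences is used for cut-off arguments in \cite{CFL}. Lines that cross
the interface only once are the basis of \cite{D}, where they are provided by
the additional hypothesis. Averaging over levels is De Giorgi's device, and the
insertion of cells into a mollification follows \cite{PI}. The map in Lemma
\ref{curve} satisfies the distortion inequality studied by Iwaniec, Verchota and
Vogel \cite{IVV}, and is similar in spirit to their example vanishing on a
half-plane.

\begin{remark}
We do not decide (Q) under \eqref{H} for a general finite set of wells, or for
two wells with the same gradient component. Frame-indifferent potentials are
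not covered either. Notations and standard facts are collected in the Appendix.
\end{remark}

\section{Preliminary results}
In Sections 2 and 3 we make the assumptions of Theorem \ref{thmA}. We write
$\E:=I_1$ and
\[
[v]:=|v|^p+\sum_{j=1}^n|\nabla^jv|^q,\qquad
\langle v\rangle:=\min_{b\in Z}\,[v-b].
\]
Thus the density of $\E(v)$ is at most $C\langle v\rangle$, and
$\langle v+r\rangle\le C(\langle v\rangle+[r])$. Fix a smooth Lipschitz function
$\theta:\V\to[0,1]$ equal to $0$ on a ball $B_c(\alpha)$ and to $1$ on
$B_c(\beta)$.

\begin{lemma}\label{local}
If $B$ is a ball of radius $3$ and $\E(v;B)<\infty$, then there is $b\in Z$ with
$\int_B[v-b]\le C\,\E(v;B)$.
\end{lemma}
\begin{proof}
Let $n=1$. By the Poincar\'e inequality for $\theta(v)$, one of the sets
$\{v\in B_c(\alpha)\}$ and $\{v\in B_c(\beta)\}$, say the second, has measure at
most $C\int_B|\nabla v|^q$. On this set $|v-\alpha|\le C$, and outside it
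$|v-\alpha|\le C\dist(v,Z)$. So $b=\alpha$ works.

Let $n\ge2$, so that $q=p$. There is a polynomial $P$ of degree less than $n$
with $\|v-P\|_{W^{n,p}(B)}\le C\|\nabla^nv\|_{L^p(B)}$. For some $b\in Z$ we have
$|v-b|=\dist(v,Z)$ on a set $B'\subset B$ with $|B'|\ge|B|/2$. These polynomials
form a finite-dimensional space and the nonzero ones vanish only on null sets.
By compactness, $\|P-b\|_{W^{n,p}(B)}\le C\|P-b\|_{L^p(B')}$ with $C$
independent of $B'$. The triangle inequality completes the proof.
\end{proof}

We next describe the limiting fields. Let $v\in BV(U,Z)\cap\B(U)$. If
$\Ha^{N-1}(J_v)=0$, then $v$ is locally constant. Otherwise the jump conditions
give
\begin{equation}\label{compat}
\beta-\alpha=(a\otimes\nu,H,b_0),\qquad a\ne0,\quad H\nu=0 .
\end{equation}
This determines $\nu$ up to sign. Hence $\nu_v=\pm\nu$, and locally $v$ is a
function of $x\cdot\nu$ with finitely many jumps. Call a closed cube
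$x+\varrho\,\overline{Q(\nu)}\subset U$ \emph{flat} if near it $v$ equals
$\eta(\cdot-x)$ for an admissible jump $\eta$. By Vitali's covering theorem,
finitely many disjoint flat cubes cover $J_v$ up to a set of arbitrarily small
$\Ha^{N-1}$-measure.

The following lemma is standard, compare \cite{CFL,PII}.

\begin{lemma}\label{compact}
Let $U$ be bounded and open, $\e_i\to0$ and $I_{\e_i}(v_i;U)\le C_0$. Then a
subsequence converges in $L^1(U)$ to some $v\in BV(U,Z)\cap\B(U)$, and along it
$\liminf I_{\e_i}(v_i;U)\ge\int_{J_v}E_{abst}\,d\Ha^{N-1}$.
\end{lemma}
\begin{proof}
Since $\nabla\theta$ vanishes near $Z$,
\[
|\nabla(\theta(v_i))|\le\frac C{\e_i}\big(|\e_i\nabla v_i|^q+\dist(v_i,Z)^p\big).
\]
Rescale Lemma \ref{local} and integrate it over the centers of the balls. This
gives $\limsup_i\int_{U'}|\nabla(\theta(v_i))|\le CC_0$ for all
$U'\subset\subset U$, with $C$ independent of $U'$. So a subsequence of the
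bounded functions $\theta(v_i)$ converges in $L^1(U)$ to a $BV$ function. Also
$|v_i-\alpha-\theta(v_i)(\beta-\alpha)|\le C\dist(v_i,Z)\to0$ in $L^p(U)$, and
$\B(U)$ is closed under $L^1$ convergence. This proves compactness. On a flat
cube of side $\varrho$ the lower limit of the energy is at least
$\varrho^{N-1}E_{abst}$, by scaling. Summing over disjoint flat cubes gives the
lower bound.
\end{proof}

If there is no admissible jump, Theorem \ref{thmA} follows from Lemma
\ref{compact}. Otherwise fix one, say $\eta$, and let $K$ be its value of
$E_{abst}$. Mollification of $\eta$ shows that $K<\infty$. After an orthogonal
change of variables, a relabeling of the wells and the subtraction of a
constant, we have
\[
\alpha=0,\qquad\nu=e_N,\qquad Q(\nu)=Q_1,\qquad\eta=\beta\,1_{\{x_N>0\}},
\]
where $Q_L:=(-L/2,L/2)^N$. Using \eqref{compat}, define a linear map
$T:\R^N\to\V$ by
\[
T\xi:=\big(a\otimes\xi,\ \xi_NH-(H\xi)\otimes e_N,\ \xi_Nb_0\big).
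\]
Then $Te_N=\beta$. Moreover $T\nabla\phi\in\B$ for every scalar
$\phi\in W^{1,1}_{loc}$, because the divergence of the second component is
$H\nabla\partial_N\phi-\partial_N(H\nabla\phi)=0$. To $v=(\nabla u,h,\psi)$ we
associate the scalar function
\[
\phi:=a\cdot u/|a|^2 .
\]
Its gradient is a linear function of $v$, equal to $0$ where $v=0$ and to $e_N$
where $v=\beta$.

\begin{lemma}\label{box}
Let $R=(0,s)^{N-1}\times(-s,s)$ and $v\in\B(R)\cap L^1$. Suppose that the mean
of $\partial_N\phi$ is at most $1/2$ on the lower half of $R$ and at least $1/2$
on the upper half. Then $\E(v;R)\ge(K-o(1))s^{N-1}$ as $s\to\infty$, uniformly
in $v$.
\end{lemma}
\begin{proof}
Otherwise $\E(v_i;R_i)\le(K-\delta)s_i^{N-1}$ for some $\delta>0$ and
$s_i\to\infty$. Rescale by $s_i$ and apply Lemma \ref{compact}. The limit is
$\beta f(x_N)$, where $f\in BV((-1,1),\{0,1\})$ and
$\int_{-1}^0f\le\frac12\le\int_0^1f$. Such an $f$ cannot be nonincreasing, so it
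has a jump from $0$ to $1$. The lower bound in Lemma \ref{compact} then gives
$K-\delta\ge K$.
\end{proof}

\section{Upper bound construction}
Fix a mollifier $\rho\in C_c^\infty(B_1)$ with $\rho\ge0$ and $\int\rho=1$. The
main step is to show that $K$ can be approached by compactly supported
perturbations of the mollified jump.

\begin{proposition}\label{cell}
For every $\delta>0$ there are $L>4$, $|\ell|\le L/4$ and
$\chi\in C_c^\infty(Q_L,\V)\cap\B(\R^N)$ such that, with
$v_*:=\rho*(\beta\,1_{\{x_N>\ell\}})$,
\[
\E(v_*+\chi;Q_L)\le(K+\delta)L^{N-1}.
\]
\end{proposition}
The proof occupies the next two subsections.

\subsection{Structure of an optimal sequence}
By the definition of $K$, a diagonal argument and rescaling, there are a
sequence $L\to\infty$ and fields $v=v_L\in\B(Q_L)$ with
\begin{equation}\label{opt}
\E(v;Q_L)=(K+o(1))L^{N-1},\qquad\|v-\eta\|_{L^1(Q_L)}=o(L^N).
\end{equation}
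We always take $L$ large. Put
\begin{gather*}
s:=\log L,\qquad\sigma:=L^{1-1/p},\qquad
D:=Q_{L-10}=D'\times D_N\subset\R^{N-1}\times\R,\\
\mu(A):=\E(v;A\cap Q_L),\qquad g(x):=\mu(B_3(x))^{1/p},\\
\bar\phi:=\rho*\phi,\qquad r:=v-T\nabla(\rho*\bar\phi)\in\B(Q_{L-4}).
\end{gather*}
By Lemma \ref{local} and Jensen's inequality, for every $x\in Q_{L-6}$ there is
$i(x)\in\{0,1\}$ such that
\begin{gather}
\sup_{B_2(x)}|\nabla\bar\phi-i(x)e_N|\le Cg(x),\label{pt1}\\
\sup_{B_1(x)}\big[T\nabla(\rho*\bar\phi)-i(x)\beta\big]+\int_{B_1(x)}[r]
\le Cg(x)^p.\label{pt2}
\end{gather}

Consider the cells $P\subset D'$ of the grid $s\mathbb Z^{N-1}$. Their number is
$(1+o(1))(L/s)^{N-1}$. Over each $P$ consider the cubes $P\times(js,js+s)$,
$j\in\mathbb Z$, contained in $\{|x_N|<L/4\}$. By \eqref{opt}, for all but a
fraction $o(1)$ of the cells, the mean of $\partial_N\phi$ is less than $1/2$ on
some such cube with $j<0$ and greater than $1/2$ on one with $j\ge0$. Over each
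of these cells we can choose two consecutive cubes that form a set as in Lemma
\ref{box}. We call it the \emph{box} over $P$. If $S'$ is the union of the boxes
over all but a fraction $\vartheta$ of the cells, then Lemma \ref{box} and
\eqref{opt} give
\begin{equation}\label{conc}
\mu(Q_L\setminus S')\le(K\vartheta+o(1))L^{N-1}.
\end{equation}

Let $S$ be the union of all boxes and $S^+$ its $3$-neighborhood. Then
$|S^+|\le CsL^{N-1}$ and $\int g^p\le CL^{N-1}$, while
$\int_{\R^N\setminus S^+}g^p\le C\mu(Q_L\setminus S)=o(L^{N-1})$. H\"older's
inequality on $S^+$ and on $Q_{L+6}\setminus S^+$ yields
\begin{equation}\label{gsmall}
\int_{\R^N}g\le Cs^{1-1/p}L^{N-1}+o(L^{N-1/p})=o(\sigma L^{N-1}).
\end{equation}

\begin{lemma}\label{flat}
There are $c\in\R$ and $|\ell|\le L/4$ such that the functions
\[
\phi_0:=c+(x_N-\ell)_+,\qquad w:=\bar\phi-\phi_0,\qquad
\omega(x'):=\sup_{x_N\in D_N}|w(x',x_N)|
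\]
satisfy
\begin{equation}\label{key}
\int_{D'}\min\{\omega,\sigma\}\,dx'+\int_{D\cap\{|w|<\sigma\}}|\nabla w|\,dx
=o(\sigma L^{N-1}).
\end{equation}
\end{lemma}
\begin{proof}
We first show that most vertical lines change phase only once. By \eqref{pt1}
there is $c_1>0$ such that $g(x)<c_1$ implies
$|\nabla\bar\phi(x)-i(x)e_N|<1/4$. Take a maximal $6$-separated subset of
$\{g\ge c_1\}\setminus S^+$. The balls of radius $3$ around its points are
disjoint, miss $S$, and have $\mu$-measure at least $c_1^p$. Hence
$\{g\ge c_1\}\setminus S^+$ is covered by $o(L^{N-1})$ balls of radius $6$.

Let $G$ be the set of $x'\in D'$ with the following properties: $x'$ lies in a
cell that carries a box, at distance more than $3$ from the boundary of the
cell; the vertical line through $x'$ misses the above balls of radius $6$; and
\[
\int_{D_N}|\partial_N\bar\phi(x',x_N)-1_{\{x_N>0\}}|\,dx_N<L/10 .
\]
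Then $|D'\setminus G|=o(L^{N-1})$. For $x'\in G$ the vertical line meets $S^+$
in an interval of length $2s+6$, whose center $\ell(x')$ satisfies
$|\ell(x')|\le L/4$. On each of the two remaining intervals of $D_N$ we have
$g<c_1$, so $i$ is constant there by the continuity of $\nabla\bar\phi$. The
last property of $G$ forces $i=0$ on the lower interval and $i=1$ on the upper
one. Put $c(x'):=\bar\phi(x',\ell(x'))$ and
$\gamma(x'):=s+\int_{D_N}g(x',x_N)\,dx_N$. Integrating \eqref{pt1}, we get
\begin{equation}\label{line}
\sup_{x_N\in D_N}\big|\bar\phi(x',x_N)-c(x')-(x_N-\ell(x'))_+\big|
\le C\gamma(x'),\qquad x'\in G.
\end{equation}
Compare two such lines, first on $\{x_N<-L/4\}$ and then on $\{x_N>L/4\}$. For
$x',y'\in G$ this gives
\begin{multline*}
|c(x')-c(y')|+|\ell(x')-\ell(y')|\\
\le C\Big(\gamma(x')+\gamma(y')
+\frac1L\int_{D_N}|\bar\phi(x',x_N)-\bar\phi(y',x_N)|\,dx_N\Big).
\end{multline*}
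By \eqref{pt1}, $|\nabla'\bar\phi|\le Cg$. The Poincar\'e inequality on
horizontal slices and \eqref{gsmall} show that the mean of the right side over
$G\times G$ is $o(\sigma)$. Fix $y'\in G$ for which its mean over $x'\in G$ is
$o(\sigma)$, and take $c:=c(y')$, $\ell:=\ell(y')$. By \eqref{line},
$\int_G\omega=o(\sigma L^{N-1})$. This bounds the first term in \eqref{key}.

For the second term we use that $w$ is almost monotone on each side of
$\{x_N=\ell\}$. Indeed, \eqref{pt1} gives $\partial_Nw\ge-Cg$ for $x_N<\ell$ and
$\partial_Nw\le Cg$ for $x_N>\ell$. The same inequalities hold for
$\hat w:=\max\{-\sigma,\min\{w,\sigma\}\}$. Therefore, for every $x'\in D'$,
\[
\int_{D_N}|\partial_N\hat w|\,dx_N\le4\min\{\omega(x'),\sigma\}
+C\int_{D_N}g\,dx_N .
\]
We integrate over $D'$ and use $|\nabla'w|\le Cg$ and \eqref{gsmall}.
\end{proof}

\subsection{Modification of the optimal sequence in a single cube}
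Fix $0<\tau<1/8$. In this subsection $C$ does not depend on $\tau$, and
$o(\cdot)$ refers to $L\to\infty$ with $\tau$ fixed. Let $\zeta(x)=\zeta_1(x/L)$,
where $\zeta_1\in C_c^\infty(Q_{1-\tau},[0,1])$ equals $1$ near
$\overline{Q_{1-2\tau}}$ and $|\nabla\zeta_1|\le C/\tau$. Put
$\lambda:=\tau\sigma$ and $M:=\lambda(3\zeta-2)$. Then
\begin{equation}\label{M}
|\nabla M|\le CL^{-1/p},\qquad|\nabla^2M|\le C_\tau L^{-1-1/p},\qquad
|\supp\nabla M|\le C\tau L^N .
\end{equation}
For $0<t<\lambda$ we have $|M+t|\le2\lambda$, and we define
\[
w_t:=\max\big\{\min\{w,M+t\},\,-M-t\big\},\qquad
y_t:=T\nabla\big(\rho*(\phi_0+w_t)\big).
\]
Where $\zeta=0$ we have $w_t=2\lambda-t$, and we extend $w_t$ to $\R^N$ by this
constant. So $y_t\in\B(\R^N)$ is smooth and $y_t-v_*$ has compact support in
$D$. Where $\zeta=1$ and $|w|\le\lambda$ we have $w_t=w$. Thus, setting
\[
\Sigma:=\big(D\setminus Q_{(1-2\tau)L}\big)\cup\{x\in D:|w(x)|\ge\lambda\},\qquad
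U:=\{x\in D:\dist(x,\Sigma)\le1\},
\]
we have
\begin{equation}\label{same}
y_t+r=v\qquad\text{in }D\setminus U .
\end{equation}
Finally let $U_0:=U\cap\{|x_N-\ell|\le1\}$.

\begin{lemma}\label{Usmall}
$\int_U(g^p+[r])+|U_0|\le(C\tau+o(1))L^{N-1}$.
\end{lemma}
\begin{proof}
Call a box good if its $9$-neighborhood lies in $Q_{(1-2\tau)L}$, this
neighborhood has $\mu$-measure at most $s^N$, and $\omega<\lambda/2$ at some
point of its cell. The first condition fails for a fraction at most
$C\tau+o(1)$ of the cells. The second fails for a fraction $O(1/s)$, since the
neighborhoods have bounded overlap. The third fails for a fraction $o(1)$, by
\eqref{key}. On the $6$-neighborhood of a good box \eqref{pt1} gives
$|\nabla w|\le Cs^N$, and so $|w|\le\lambda/2+Cs^{N+1}<\lambda$. Good boxes are
therefore at distance at least $6$ from $\Sigma$. By \eqref{pt2}, Fubini's
theorem and \eqref{conc},
\[
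\int_U(g^p+[r])\le C\mu\big(\{\dist(\cdot,\Sigma)\le5\}\big)
\le(C\tau+o(1))L^{N-1}.
\]
If $x\in U_0$ and $g(x)<1$, then $|\nabla w|\le C$ on $B_2(x)$. In that case
either $x$ is within distance $1$ of $D\setminus Q_{(1-2\tau)L}$, or
$\omega(x')\ge\lambda/2$. The bound for $|U_0|$ follows from \eqref{key} and
$|U\cap\{g\ge1\}|\le\int_Ug^p$.
\end{proof}

\begin{lemma}\label{level}
There is $t\in(0,\lambda)$ with
$\int_U\langle y_t\rangle\le(C\tau+o(1))L^{N-1}$.
\end{lemma}
\begin{proof}
Put
\[
\Phi(x):=g(x)^p+1_{U_0}(x)+\sup_{B_1(x)}\big(|\nabla M|^p+|\nabla^2M|^q\big).
\]
By Lemma \ref{Usmall} and \eqref{M}, $\int_U\Phi\le(C\tau+o(1))L^{N-1}$. Fix
$x\in U$ and let $B:=B_1(x)$. The value $\langle y_t\rangle(x)$ depends only on
$\nabla(\phi_0+w_t)$ in $B$. Almost everywhere this gradient is one of
$\nabla\bar\phi$ and $\nabla\phi_0\pm\nabla M$, so it is bounded in $B$ by
$C(1+g(x))$. Since $q\le p$, we get $\langle y_t\rangle(x)\le C(1+g(x)^p)$. This
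is at most $C\Phi(x)$ if $g(x)\ge1$ or $x\in U_0$.

Now let $g(x)<1$ and $x\notin U_0$. Then in $B$ the field $T\nabla\phi_0$ is
constant and belongs to $Z$, and $|\nabla w|\le C$. Call $t$ exceptional for $x$
if one of the functions
\begin{equation}\label{three}
w-M-t,\qquad w+M+t,\qquad M+t
\end{equation}
has a zero in $B$. If $t$ is not exceptional, then throughout $B$ the function
$w_t$ coincides with a single one of $w$, $M+t$, $-M-t$. In each case
$\langle y_t\rangle(x)\le C\Phi(x)$; in the first one this is \eqref{pt2}. To
treat the exceptional levels put
\[
\Theta(x):=\|\nabla M\|_\infty+1_{\{|w(x)|<\sigma\}}\sup_B|\nabla w|\le C .
\]
If $|w(x)|\ge\sigma$, then $|w|>2\lambda$ in $B$. In this case the first two
functions in \eqref{three} have no zeros in $B$, and
$|\nabla w_t|\le|\nabla M|$ there. Whatever the value of $w(x)$, it follows that
the exceptional levels have measure at most $C\Theta(x)$, and that
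$|\nabla w_t|\le\Theta(x)$ in $B$. The latter gives
$\langle y_t\rangle(x)\le C\Theta(x)$. Hence
\[
\frac1\lambda\int_0^\lambda\langle y_t\rangle(x)\,dt
\le C\Phi(x)+\frac C\lambda\Theta(x)^2 .
\]
By \eqref{pt1} the oscillation of $\nabla w$ in $B$ is at most $Cg(x)$. Since
$|\nabla w|\le C$ in $B$,
\[
\Theta(x)^2\le C\Big(L^{-2/p}+1_{\{|w(x)|<\sigma\}}|\nabla w(x)|+g(x)\Big).
\]
By \eqref{key} and \eqref{gsmall}, the integral of the right side over $D$ is
$o(\sigma L^{N-1})$, which is $o(\lambda L^{N-1})$. So the asserted bound holds
on average over $t$.
\end{proof}

It remains to cut off $r$. This can be done linearly, since $[r]$ is controlled
by the energy.

\begin{lemma}\label{rest}
There is $\tilde r\in\B(\R^N)\cap W^{n,q}\cap L^p$, compactly supported in $D$
and equal to $r$ in $Q_{(1-2\tau)L}$, such that
$\int_U[\tilde r]\le(C\tau+o(1))L^{N-1}$.
\end{lemma}
\begin{proof}
Write $r=(\nabla u_r,h_r,\psi_r)$, where $u_r$ has zero mean on
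$Q_{(1-\tau)L}$. Let $\mathcal R$ be the Bogovski\u{\i} operator of
$\mathcal A:=Q_{1-\tau}\setminus\overline{Q_{1-2\tau}}$ (Theorem \ref{bog}),
rescaled to $L\mathcal A$ and applied to each component. The function
$h_r\nabla\zeta=\Div(\zeta h_r)$ has zero mean and compact support in
$L\mathcal A$. Extending by zero, set
\[
\tilde r:=\zeta r+r',\qquad
r':=\big(u_r\otimes\nabla\zeta,\,-\mathcal R(h_r\nabla\zeta),\,0\big).
\]
Then $\tilde r\in\B(\R^N)$, and $r'$ vanishes outside $L\mathcal A$. In the
variable $x/L$ the map $r\mapsto r'$ is a linear operator independent of $L$. It
is bounded from $L^p$ to $W^{1,p}$, and from $W^{j-1,q}$ to $W^{j,q}$ for
$1\le j\le n$.

By \eqref{pt2} and \eqref{gsmall}, $\int_D[r]\le CL^{N-1}$ and
$\int_D|r|=o(L^{N-1/p})$. So $L^{1/p}r(L\,\cdot)$ is bounded in
$L^p(Q_{1-\tau})$ and tends to $0$ in $L^1$, hence weakly in $L^p$. By Rellich's
theorem $L^{1/p}r'(L\,\cdot)\to0$ in $L^p$, that is, $\int|r'|^p=o(L^{N-1})$.
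For $1\le j\le n$, scaling and the Leibniz rule give
\[
\int_D|\nabla^j\tilde r-\zeta\nabla^jr|^q
\le C_\tau\sum_{l<j}L^{(l-j)q}\int_D|\nabla^lr|^q
\le C_\tau L^{N-q}=o(L^{N-1}).
\]
Thus $\int_U[\tilde r]\le C\int_U[r]+o(L^{N-1})$, and Lemma \ref{Usmall} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cell}]
Let $\tilde v:=y_t+\tilde r$, with $t$ from Lemma \ref{level}. By \eqref{same},
$\tilde v=v$ in $D\setminus U$. In $Q_L\setminus D$ we have $\tilde v=v_*$, and
the energy there is $O(L^{N-2})$. Therefore
\begin{align*}
\E(\tilde v;Q_L)&\le\E(v;Q_L)+C\int_U\big(\langle y_t\rangle+[\tilde r]\big)
+O(L^{N-2})\\
&\le(K+C\tau+o(1))L^{N-1}.
\end{align*}
Choose first $\tau$ and then $L$ so that this is at most $(K+\delta/2)L^{N-1}$.
The field $\tilde v-v_*\in\B(\R^N)$ has compact support in $Q_L$. Its
mollifications belong to $\B(\R^N)$ and converge to it in $W^{n,q}\cap L^p$.
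Since $F$ is continuous and satisfies \eqref{H}, the energy is continuous under
this convergence. We take for $\chi$ a sufficiently fine mollification.
\end{proof}

\subsection{The approximating sequence in a general domain}
\begin{proof}[Proof of Theorem \ref{thmA}]
The field
\[
x\mapsto v_*(Lx)+\sum_{j\in\mathbb Z^{N-1}\times\{0\}}\chi(L(x-j))
\]
belongs to $\mathcal D_{per}$, and its energy $I_{1/L}$ on $Q_1$ is at most
$K+\delta$. So $E_{per}\le E_{abst}$. The admissible jump was arbitrary, and (a)
follows. Lemma \ref{compact} gives (b) and the lower bound in (c).

For the upper bound let $v\in BV(\Omega,Z)\cap\B(\Omega)$. Then $v=T\nabla\phi$
with $\nabla\phi\in\{0,e_N\}$. Since $\Omega$ is Lipschitz, there are a smooth
partition of unity $\vartheta_1,\dots,\vartheta_l$ on $\overline\Omega$ and
mollifiers $\rho_1,\dots,\rho_l\in C_c^\infty(B_1)$ with the following property:
for small $\e$ the segment $[x,x-\e y]$ lies in $\Omega$ whenever
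$x\in\Omega\cap\supp\vartheta_j$ and $y\in\supp\rho_j$.

Given $\delta>0$, choose finitely many disjoint flat cubes whose complement
$\Omega'$ in $\Omega$ satisfies $|Dv|(\Omega')<\delta$. Let
$\theta_0\in C_c^\infty(\Omega,[0,1])$ equal $1$ near these cubes. Put
$\rho_0:=\rho$ and $\theta_j:=(1-\theta_0)\vartheta_j$ for $j\ge1$. With
$\rho_{j,\e}:=\e^{-N}\rho_j(\cdot/\e)$ define
\begin{gather*}
v^0_\e:=T\nabla\Big(\sum_{j=0}^l\theta_j\,(\rho_{j,\e}*\phi)\Big),\\
\Delta_\e(x):=\sum_{j=0}^l\theta_j(x)\int_{\supp\rho_j}|v(x-\e y)-v(x)|\,dy\le C.
\end{gather*}
Then, with $C$ independent of $\delta$,
\[
|v_\e^0-v|+\sum_{i=1}^n\e^i|\nabla^iv^0_\e|\le C\Delta_\e+C_\delta\,\e .
\]
Indeed, in the Leibniz formula the terms with no derivative on $\theta_j$ give
$C\Delta_\e$. The terms with derivatives on both factors are $O(\e)$, because
$\nabla\phi$ is bounded. The terms with all derivatives on $\theta_j$ add up to
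$O(\e)$, because $\sum\theta_j=1$ and $|\rho_{j,\e}*\phi-\phi|\le\e$. By
\eqref{H} and the translation estimate for $BV$ functions,
\[
I_\e(v^0_\e;\Omega')\le C|Dv|\big(\{x\in\Omega:\dist(x,\Omega')<2\e\}\big)
+C_\delta\,\e^{q-1}.
\]
The boundaries of the cubes are $|Dv|$-null, so the upper limit of the right
side is at most $C\delta$.

In a flat cube of side $\varrho$ the field $v_\e^0$ is the jump mollified by
$\rho_{0,\e}$. Take $L,\ell,\chi$ from Proposition \ref{cell}, applied to the
jump that occurs in this cube. Add to $v_\e^0$ one layer of
$\lfloor\varrho/(\e L)\rfloor^{N-1}$ translates of $\chi(\cdot/\e)$, supported in
disjoint subcubes of side $\e L$ and placed so that the level $x_N=\ell$ of
$\chi$ lies on $J_v$. The energy of the cube is then at most
$(E_{abst}+\delta)\varrho^{N-1}+O(\e)$. Doing this in all the cubes, we obtain
smooth fields $v_\e\in\B(\Omega)$, bounded uniformly in $\e$, with $v_\e\to v$ in
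$L^1$ and
\[
\limsup_{\e\to0}I_\e(v_\e)\le K^*(v)+C\delta .
\]
A diagonal argument as $\delta\to0$ completes the proof.
\end{proof}

\section{The counterexamples}
Now $N=2$. For $z=(z_1,z_2)$ with values in $\mathbb C^2=\R^4$ put
\[
\J(\nabla z):=\det\nabla z_1+\det\nabla z_2
=\operatorname{Im}\sum_{l=1}^2\overline{\partial_1z_l}\,\partial_2z_l .
\]
This quadratic form is invariant under rotations of $x$, and
$|\J(\xi)|\le|\xi|^2/2$.

\begin{lemma}\label{curve}
Let $0<\gamma<1$. Let $f\in C^\infty(\R)$ satisfy $f'>0$, $f(t)=e^t$ for $t\le0$,
and $f(t)=2t^\gamma$ for $t\ge1$. There is $z^0\in C^\infty(\R^2,\mathbb C^2)$
with
\[
\J(\nabla z^0)=\tfrac12f'(x_2),\qquad|\nabla z^0|^2\le Cf'(x_2),\qquad
|\nabla^2z^0|^2\le\frac{Cf'(x_2)}{1+(x_2)_+^2}.
\]
\end{lemma}
\begin{proof}
Choose smooth real functions $\theta_j$, $j\ge0$, with $\sum\theta_j^2=1$ on
$\R$, $\supp\theta_0\subset(-\infty,2)$,
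$\supp\theta_j\subset(2^{j-1},2^{j+1})$ for $j\ge1$, and
$|\theta_j^{(l)}|\le C2^{-jl}$ for $l\le2$. Let $r_j:=2^{j/2}f^{1/2}\theta_j$ and
\[
z^0(x):=\Big(\sum_{j\text{ even}}r_j(x_2)\,e^{-\mathrm i2^{-j}x_1},\
\sum_{j\text{ odd}}r_j(x_2)\,e^{-\mathrm i2^{-j}x_1}\Big).
\]
The terms of each sum have disjoint supports. Hence
\[
\J(\nabla z^0)=\sum_j2^{-j}r_jr_j'=\frac12\Big(\sum_j2^{-j}r_j^2\Big)'=\frac12f'.
\]
For $l=1,2$ we have $|\nabla^lz^0|^2\le Cx_2^{1+\gamma-2l}$ if $x_2\ge1$, and
$|\nabla^lz^0|^2\le Ce^{x_2}$ if $x_2\le1$. These are the required bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The fields are $v=(\nabla z,\psi)$, with $\psi$ valued in $\R^2$. In the
gradient cases $\psi=\nabla\varphi$, so that $v=\nabla u$ with $u=(z,\varphi)$.
In the remaining case $\psi$ is unconstrained. Let $Y:=\{0,e_2\}$ if $Z$ is to
have two points, and $Y:=\{0,\pm e_1,\pm e_2\}$ if it is to have five. Fix
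$V\in C^\infty(\R^2)$ with bounded Hessian and comparable to $\dist(\cdot,Y)^2$.
Fix $\vartheta\in C_c^\infty(B_{1/2},[0,1])$ equal to $1$ on $B_{1/4}$. Since
$V>0$ on $\supp\nabla\vartheta$, there is $c_0>0$ such that
$2\sqrt V\ge c_0|\nabla\vartheta|$ for both choices of $Y$. Put
\[
Z:=\{0\}\times Y,\qquad X(\xi,\psi):=|\xi|^2+V(\psi).
\]

\emph{Step 1: the profiles and the potential.} Apply Lemma \ref{curve} with
$0<\gamma<1-2/p$, so that $(f')^{p/2}\in L^1(\R)$. Consider an admissible jump
with $v^\pm=(0,\psi^\pm)$. Reversing $\nu$ if necessary, we may assume
$\psi^+\ne0$. Use positively oriented orthonormal coordinates with
$x_2=x\cdot\nu$. Let $\psi^0$ be obtained by mollifying the jump of $\psi$ with
a fixed kernel supported in $B_1$. It depends only on $x_2$, equals $\psi^\pm$
for $\pm x_2\ge1$, and is a gradient in the gradient cases. Put
$v^0:=(\nabla z^0,\psi^0)$. Since $V(\psi^0)$ is bounded and vanishes for
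$|x_2|\ge1$, there is $\Lambda>0$, the same for all jumps, such that
\begin{equation}\label{cone}
X(v^0)\le\tfrac12\Lambda f'(x_2)=\Lambda\J(\nabla z^0).
\end{equation}
For $0<\kappa<1$ define
\[
W:=\frac{(X-\Lambda\J)_+^2}{X}+\kappa\big(X^{p/2}+\vartheta(\psi)X\big),
\]
with $W:=0$ on $Z=\{X=0\}$. As $|\J|\le X/2$, the first term is $O(X)$, and its
gradient is $O(|\nabla X|+|\nabla\J|)$, which tends to $0$ at $Z$. So $W\in C^1$
and \eqref{gap} holds. The inequality $(1-t)_+^2\ge1-2t$ gives
$W\ge X-2\Lambda\J$. Therefore, for every field $v=(\nabla z,\psi)$,
\begin{equation}\label{calib}
\e|\nabla v|^2+\frac1\e W(v)\ge c_0|\nabla(\vartheta(\psi))|
-\frac{2\Lambda}\e\J(\nabla z).
\end{equation}

\emph{Step 2: straight interfaces are cheap.} By \eqref{cone}, the first term of
$W$ vanishes on $v^0$. Also $\vartheta(\psi^0)=0$ for $x_2\ge1$. Hence
$\kappa|\nabla v^0|^2+W(v^0)\le C\kappa f_1(x_2)$, where $C$ does not depend on
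$\kappa$ and
\[
f_1(t):=\frac{f'(t)}{1+t_+^2}+f'(t)^{p/2}\in L^1(\R).
\]
The fields $v_\e(x):=v^0(\sqrt\kappa\,x/\e)$ belong to $\B(\R^2)$, are uniformly
bounded, and converge to $\eta$ almost everywhere. Their energy density is at
most $C\frac\kappa\e f_1(\sqrt\kappa\,x_2/\e)$. So if $\Omega$ is $Q(\nu)$ or a
disc centered at $0$,
\begin{equation}\label{cheap}
(\Gamma\text{-}\limsup I_\e)(\eta)\le C_1\sqrt\kappa\;\Ha^1(\Omega\cap J_\eta),
\end{equation}
with $C_1$ independent of $\kappa$ and $\Omega$. In particular
$E_{abst}\le C_1\sqrt\kappa$ for all admissible jumps. We fix $\kappa$ with
$14\,C_1\sqrt\kappa\le\delta$.

\emph{Step 3: proof of (a).} Let $\psi^-=0$ and $\psi^+=\nu=e_2$, and let
$(\nabla z,\psi)\in\mathcal D_{per}$. The function $z(\cdot+e_1)-z$ is constant
and vanishes for $x_2>1/2$. So $z$ is periodic in $x_1$, and it is constant on
the top and on the bottom of $Q(\nu)$. By Stokes' theorem
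$\int_{Q(\nu)}\J(\nabla z)=0$. Along each vertical segment $\vartheta(\psi)$ goes
from $1$ to $0$. Integrating \eqref{calib} we get $E_{per}\ge c_0$. Together
with \eqref{cheap} this proves (a).

\emph{Step 4: proof of (b).} Let $v=(0,\psi)$, where
\[
\psi=\nabla\big(1-\max\{|x_1|,|x_2|\}\big)_+\qquad\text{or}\qquad
\psi=e_2\,1_{(-1,1)^2}
\]
in the gradient case and in the unconstrained case respectively. In both cases
$\Ha^1(J_v)<14$, so $K^*(v)\le\delta$. Also $\vartheta(\psi)=1-1_{(-1,1)^2}$ has
total variation $8$ in $B_2$. Let $\Omega=B_R$, where $R$ is large depending on
$\kappa$ and $p$. Suppose that along a sequence $\e\to0$ there are
$v_\e=(\nabla z_\e,\psi_\e)\to v$ in $L^1(\Omega)$ with $I_\e(v_\e)\le c_0$.
Since $\psi_\e\to0$ in $L^1(B_R\setminus B_2)$, for small $\e$ there is a radius
$\varrho=\varrho_\e\in(2,R)$ such that $v_\e$ restricts to an $H^1$ function on
$\partial B_\varrho$ and
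\begin{equation}\label{circle}
\int_{\partial B_\varrho}\Big(\e|\nabla v_\e|^2+\frac1\e W(v_\e)+|\psi_\e|\Big)
\,d\Ha^1\le\frac{3c_0}{\varrho\log(R/2)}.
\end{equation}
If $R$ is large, then $|\psi_\e|<1/8$ somewhere on this circle. Since
$W\ge\kappa V^{p/2}$, an arc on which $|\psi_\e|$ passes from $1/8$ to $1/4$
contributes at least $\int2\sqrt{W(v_\e)}\,|\nabla\psi_\e|\ge c(\kappa,p)>0$ to
\eqref{circle}. For large $R$ this is impossible. So $\vartheta(\psi_\e)=1$ and
$W(v_\e)\ge\kappa|\nabla z_\e|^2$ on the whole circle. Stokes' theorem,
Wirtinger's inequality and \eqref{circle} give
\[
\Big|\int_{B_\varrho}\J(\nabla z_\e)\,dx\Big|
\le\frac\varrho2\int_{\partial B_\varrho}|\nabla z_\e|^2\,d\Ha^1
\le\frac{3c_0\,\e}{2\kappa\log(R/2)} .
\]
Integrate \eqref{calib} over $B_\varrho$ and use the lower semicontinuity of the
total variation in $B_2$. We obtain
\[
\liminf I_\e(v_\e)\ge8c_0-\frac{3\Lambda c_0}{\kappa\log(R/2)}>c_0
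\]
for large $R$, a contradiction. Thus $(\Gamma\text{-}\liminf I_\e)(v)\ge c_0$.

Finally, suppose that a $\Gamma$-limit along a sequence on this disc had a
density $E(v^+,v^-,\nu)$. By \eqref{cheap}, $E\le C_1\sqrt\kappa$ for all
admissible jumps. The value of the limit at $v$ would then be at most $\delta$,
which we have just excluded.
\end{proof}

\begin{remark}
Theorem \ref{thmA}(a) also fails for general compact sets of wells, even if
\eqref{H} holds with $p=q=2$. Let $Z'$ be the closure of the range of the
profile $v^0$ for the jump of Step 3, and let $W$ be any continuous function
comparable to $\dist(\cdot,Z')^2$. The fields $v^0(x/\sqrt\e)$ show that
$E_{abst}=0$. Given $b$, let $b'\in Z'$ be a nearest point. By \eqref{cone} and
Taylor's formula,
\[
(X-2\Lambda\J)(b)\le-X(b')+C\sqrt{X(b')}\,|b-b'|+C|b-b'|^2\le C'W(b).
\]
The argument of Step 3 then gives $E_{per}>0$.
\end{remark}

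\appendix
\section{Appendix: Notations and standard results}
\begin{itemize}
\item We write $x=(x',x_N)$, $\nabla'$ for the gradient in $x'$, and
$e_1,\dots,e_N$ for the standard base. $B_\varrho(x)$ is an open ball,
$B_\varrho=B_\varrho(0)$, $1_A$ is the indicator of $A$, $|A|$ is its Lebesgue
measure, and $t_+=\max\{t,0\}$. The divergence of a matrix field is taken row by
row.
\item For $v\in BV$ we denote by $J_v$, $\nu_v$, $v^\pm$ the jump set, its
normal and the traces; see \cite{AFP}. If $v$ takes finitely many values, then
$Dv=(v^+-v^-)\otimes\nu_v\,\Ha^{N-1}\llcorner J_v$. If
$v=(\nabla u,h,\psi)\in BV\cap\B$, then $\Ha^{N-1}$-a.e.\ on $J_v$ the jump of
$\nabla u$ has the form $a\otimes\nu_v$, and $(h^+-h^-)\nu_v=0$.
\item If $v\in BV(U)$ and $[x,x+y]\subset U$ for all $x\in A$, then
$\int_A|v(x+y)-v(x)|\,dx\le|y|\,|Dv|(U)$.
\end{itemize}

\begin{theorem}[Bogovski\u{\i}; see \cite{BS} and
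{\cite[Section III.3]{Ga}}]\label{bog}
Let $\mathcal A\subset\R^N$ be a bounded connected Lipschitz domain. There is a
linear operator $\mathcal R$, defined on functions with zero mean, such that
$\Div\mathcal Rf=f$ and $\mathcal R$ is bounded from $W_0^{j,q}(\mathcal A)$ to
$W_0^{j+1,q}(\mathcal A,\R^N)$ for all integers $j\ge0$ and all $1<q<\infty$.
\end{theorem}

\end{document}
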